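\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Rmk}[Thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\cW}{\mathcal W}
\newcommand{\cU}{\mathcal U}
\newcommand{\cO}{\mathcal O}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\la}{\lessapprox}
\newcommand{\step}[1]{\medskip\noindent\underline{#1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}
\title{The stability threshold for the near-critical reflection of internal waves}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
An internal wave which hits a slope parallel to its reflected rays is focused into a viscous boundary layer. We determine the amplitude at which this layer loses its stability, for the two-dimensional Boussinesq equations with viscosity $\nu$ and a no-slip wall. For an incident beam of amplitude $a$, the threshold is $a\asymp\nu^{7/9}$, for every slope angle and every Prandtl number. If $\sigma=a\nu^{-7/9}$ is below a fixed constant, the boundary layer description holds for all times and is nonlinearly stable, uniformly in $\nu$. If $\sigma$ is large, a subharmonic resonance amplifies perturbations by more than any power of $\sigma$, until their gradient exceeds that of the layer. At the threshold, the Reynolds number and the Richardson number of the layer both tend to infinity. The stability proof rests on an improved Hardy inequality for viscous internal waves.
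\end{abstract}

\section{Main results}

When an internal wave meets a bottom whose slope matches the inclination of its rays, its energy is squeezed into a thin layer along the wall. Such layers matter in oceanography because they can break down and mix the fluid. The basic question is therefore how strong the incident wave must be for the layer to become unstable.

Let $\gamma\in(0,\pi/2)$ be the slope angle, $x$ the coordinate along the slope and $y>0$ the distance to it. We normalize the Brunt-V\"ais\"al\"a frequency to $1$, so that the critical frequency is $\omega_0=\sin\gamma$. The velocity $v=(u,w)$ and the buoyancy $b$ form a vector $\cW=(v,b)$, which solves the {\bf Boussinesq equations} in $\R^2_+$:
\begin{equation}\label{B}
\begin{gathered}
\p_t\cW+L\cW+\nabla p+v\cdot\nabla\cW=\nu D\Delta\cW,\qquad \dv v=0,\\
u=w=\p_yb=0\quad\text{on }y=0 .
\end{gathered}
\end{equation}
Here $L\cW=(-b\sin\gamma,-b\cos\gamma,u\sin\gamma+w\cos\gamma)$, $D=\mathrm{diag}(1,1,\kappa_0)$ with $\kappa_0>0$ fixed, and $\nabla p$ stands for $(\p_xp,\p_yp,0)$.

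\subsection{Physical predictions for the onset of instability}

$\bullet$ {\bf The laminar layer.} The inviscid reflection law of Phillips \cite{Ph} is singular at the frequency $\omega_0$. Dauxois and Young \cite{DY} showed that viscosity resolves the singularity in a layer of thickness $h=\nu^{1/3}$, which evolves on the time scale $1/h$. An incident wave of amplitude $a$ and wavelength $1$ produces there a velocity of order $a/h$ and a shear of order $s=a/h^2$.

Two amplitudes stand out. The Reynolds number of the layer, $a/\nu$, is of order one when $a\asymp\nu$. Its Richardson number, $s^{-2}$, is of order one when $a\asymp\nu^{2/3}$. Only then can the stratification overturn, and it is argued in \cite{DY} that overturning gives the first instability.

\medskip\noindent
$\bullet$ {\bf The parametric subharmonic instability} transfers the energy of a wave to short waves of half its frequency, at a rate proportional to its shear; see the review \cite{DJOV}. Bourget et al.\ \cite{Bou} and Karimi and Akylas \cite{KA} showed, by experiments and formal models, that in a narrow beam this gain competes with the escape of the short waves.

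Let us apply their balance to the layer. A wave of wavenumber $K/h$ leaves it at the rate $1/K$ and is damped at the rate $hK^2$. Growth requires $s\gtrsim 1/K+hK^2$. The best choice is $K=h^{-1/3}$, which gives
\[
s\gtrsim h^{1/3},\qquad\text{that is}\qquad a\gtrsim\nu^{7/9}.
\]
This differs from the overturning amplitude only by a factor $\nu^{1/9}$, so the two are hard to separate at laboratory scale. The simulations of \cite{CS} found the subharmonic instability near the critical angle, but not at it. We prove that $\nu^{7/9}$ is the true threshold as $\nu\to0$.

\subsection{Mathematical description of the threshold}

The rigorous theory of near-critical reflection is due to Bianchini, Dalibard and Saint-Raymond \cite{BDSR}. It was extended to other diffusivities in \cite{BO} and to localized beams in \cite{BP}. In these works the exact and approximate solutions are compared by Gronwall's lemma. For the nonlinear problem this costs a factor $e^{Cst}$, so the estimates of \cite{BDSR} reach the time $1/h$ of one reflection only if $a\lesssim\nu|\log\nu|$. In the other direction, triadic instability has been proved for plane waves in the whole plane, linearly in \cite{BMP} and nonlinearly, with viscosity and a sustaining force, in \cite{BFM}. There is no wall in that setting, and the secondary waves cannot escape.

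{\bf Stability} has to be proved at a Reynolds number as large as $\nu^{-2/9}$, and against all perturbations, not only the subharmonic ones. In the spirit of Kato's theory of smooth perturbations \cite{K66}, we show that a solution of the wave equation cannot concentrate in the layer, so that Hardy's inequality improves by a factor $\nu^{1/9}$. There are two obstacles.
\begin{itemize}
\item[(i)] Transport by the layer is not a perturbation, since at the threshold it displaces the relevant waves by a full wavelength. We work in a frame which moves with the layer, as Fan and Akylas \cite{FA} did in their formal study of beams.
\item[(ii)] The improvement fails at the frequencies $\pm\omega_0$ and $\pm1$, where some waves do not leave the wall. It survives there for certain components only. Because the layer shifts frequencies by $\pm\omega_0$, the energy production can be rewritten in terms of these components alone.
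\end{itemize}

{\bf Instability} is proved with the short wave method of Lifschitz--Hameiri \cite{LH} and Friedlander--Vishik \cite{FV}, combined with Grenier's high order approximate solutions \cite{G}. The short waves drive a mean flow which reaches the wall. We control it without any boundary layer expansion, by commuting the equations with the generator of dilations.

\subsection{Notation}

\begin{itemize}
\item The parameters are
\[
h=\nu^{1/3},\quad \eta=\nu^{1/9},\quad \delta=a/h,\quad s=a/h^2,\quad \sigma=s/\eta=a\nu^{-7/9}.
\]
In \cite{BDSR}, $h$ is called $\varepsilon^2$ and the unknown is $\cW/\delta$.
\item $\|\cdot\|$ is the $L^2$ norm and $\jb y=(1+y^2)^{1/2}$. The energy norm is
\[
E_T(V)=\sup_{0\le t\le T}\|V(t)\|+\nu^{1/2}\|\nabla V\|_{L^2(0,T;L^2)} .
\]
\item Stream functions are defined by $v=\nabla^\perp\psi=(\p_y\psi,-\p_x\psi)$, and $\curl v=\p_yu-\p_xw$.
\item $Z^\alpha$ is a product of $|\alpha|$ of the vector fields $\p_x$ and $x\p_x+y\p_y$.
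\end{itemize}

Fix a nonzero $A\in C_c^\infty((0,\infty)\times\R)$. Writing $\omega=\omega_0+h\Omega=\sin\theta$ with $\theta$ close to $\gamma$, we define the {\bf incident beam}
\begin{equation}\label{inc}
\cW_I=a\,\Re\iint A(k,\Omega)\begin{pmatrix}\cos(\theta+\gamma)\\-\sin(\theta+\gamma)\\ i\end{pmatrix}e^{ik(x+y\cot(\theta+\gamma))-i\omega t}\,dk\,d\Omega .
\end{equation}
It solves the linear inviscid equations. It has width $1$, duration $1/h$, and the same frequency band as the wave packets of \cite{BDSR}. The {\bf laminar reflection} is
\[
\cW^0=\cW_I+\cW_L+\cW_S,
\]
where $\cW_L$ and $\cW_S$ are the linear boundary layers of thickness $\nu^{1/3}$ and $\nu^{1/2}$ which restore the boundary conditions (Lemma \ref{lin}). For $t\ge0$, one has $\|\cW^0(t)\|\lesssim a\nu^{-1/6}$ and $\|\nabla\cW^0(t)\|\lesssim a\nu^{-1/2}$. All constants may depend on $\gamma,\kappa_0$ and $A$, but not on $a$ or $\nu$.

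\subsection{The threshold result}

For every divergence free $L^2$ initial datum tangent to the wall, \eqref{B} has a unique global weak solution of finite energy \cite[Proposition 1.1]{BDSR}. Let $\cW$ be the solution with datum $\cW^0(0)$, and $\widetilde\cW$ the solution with datum $\cW^0(0)+V_0$.

\begin{Thm}\label{main}
There exist positive constants $\sigma_0,\nu_0,s_0,c,C$ with the following properties.

\smallskip\noindent
{\bf (i) Stability.} If $\nu\le\nu_0$ and $a\le\sigma_0\nu^{7/9}$, then
\begin{equation}\label{valid}
E_\infty(\cW-\cW^0)\le C\big(a^2\nu^{-1/2}+a\nu^{1/2}\big),
\end{equation}
and
\begin{equation}\label{stab}
E_\infty(\widetilde\cW-\cW)\le C\|V_0\|\qquad\text{whenever }\|V_0\|\le c\nu .
\end{equation}

\noindent
{\bf (ii) Instability.} For every integer $N\ge1$ there exists $\sigma_N$ such that the following holds. Assume that
\[
\sigma_N\nu^{7/9}\le a\le s_0\nu^{2/3},\qquad \nu^N\le r\le N\sigma^{3/4}\nu^{13/18}.
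\]
Then there are a divergence free $V_0\in C_c^\infty(\R^2_+)$ and a time $T\le CNs^{-1}\log\sigma$ such that
\[
\|V_0\|\le\sigma^{-N}r,\qquad \|V_0\|_{H^j}\le C_{j,N}\,\nu^{-j/2}\sigma^{-N}r\quad(j\ge1),
\]
and
\[
\|(\widetilde\cW-\cW)(T)\|\ge r,\qquad \|\p_x(\widetilde\cW-\cW)(T)\|\ge\sigma^{1/4}\nu^{-4/9}r .
\]
\end{Thm}

\begin{Rmk}
\begin{itemize}
\item The threshold is sharp, with no logarithmic loss. In the range $a\le s_0\nu^{2/3}$, the best constant in \eqref{stab} is bounded for $\sigma\le\sigma_0$ and grows faster than any power of $\sigma$ as $\sigma\to\infty$.
\item Let $a=\nu^\alpha$ with $\nu$ small. If $\alpha>7/9$, the laminar description holds for all times, with a relative error $O(\nu^{4/9})$. If $2/3<\alpha<7/9$, then for any $N$ a perturbation of size $\nu^N$ in $H^N$ reaches the size $\nu^{13/18}$ in $L^2$, long before the reflection is over.
\item For the largest value of $r$, the last bound in (ii) equals $Na\nu^{-1/2}$. For large $N$, the perturbation then dissipates energy faster than the whole laminar flow. So overturning is not the first instability of the layer.
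\item The result is two-dimensional. It does not describe the flow after the time $T$, and it does not locate the transition between the constants $\sigma_0$ and $\sigma_N$.
\end{itemize}
\end{Rmk}

Section \ref{sBL} describes $\cW^0$. Section \ref{sLin} contains the main estimate, which concerns the linearized system. Parts (i) and (ii) are proved in Sections \ref{sNL} and \ref{sInst}.

\section{Linear viscous boundary layers}\label{sBL}

We follow the construction of \cite[Section 2]{BDSR}, and record the smoothness and the nondegeneracy that we need. A \emph{layer profile} is a function of $(\tau,x,Y)$, possibly depending on $h$, with two properties. Its Fourier transform in $(\tau,x)$ is supported in a fixed compact set. Each of its derivatives is $O(\jb\tau^{-n}\jb x^{-n}e^{-cY})$ for all $n$, uniformly in $h$.

\begin{Lem}\label{lin}
For small $\nu$, there are solutions
\[
\cW_L=\delta\,\Re\Big[e^{-i\omega_0t}\,\cU\Big(ht,x,\frac yh\Big)\Big],\qquad
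\cW_S=\delta h^{1/2}\,\Re\Big[e^{-i\omega_0t}\,\cU_S\Big(ht,x,\frac y{h^{3/2}}\Big)\Big]
\]
of the linear viscous equations such that $\cW^0$ satisfies the boundary conditions in \eqref{B}. Moreover:
\begin{itemize}
\item[(a)] $\cU$, $\cU_S$ and $h^{-1}(\cU-U(1,0,-i))$ are layer profiles, where $U$ is the first component of $\cU$.
\item[(b)] There are $x_0\in\R$ and $Y_0>0$, independent of $h$, such that $|\p_YU(0,x_0,Y_0)|\ge c>0$.
\item[(c)] For all $t\in\R$, $\|\nabla^j\cW_I(t)\|_{L^\infty}\lesssim a$. For $t\ge0$ and all $j,\alpha,n$,
\[
\|\nabla^jZ^\alpha\cW_I(t)\|_{L^\infty}+h^{1/2}\|\nabla^jZ^\alpha\cW_I(t)\|\lesssim a\jb{ht}^{-n}.
\]
\end{itemize}
\end{Lem}

\begin{proof}
$\bullet$ The field $(1,ik/\lambda,B_\lambda)e^{i(kx-\omega t)-\lambda y}$ solves the linear viscous equations if
\begin{gather*}
B_\lambda=\frac{\sin\gamma+ik\lambda^{-1}\cos\gamma}{i\omega+\kappa_0\nu(\lambda^2-k^2)},\\
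(k^2-\lambda^2)\big(i\omega+\nu(\lambda^2-k^2)\big)\big(i\omega+\kappa_0\nu(\lambda^2-k^2)\big)+(k\cos\gamma-i\lambda\sin\gamma)^2=0 .
\end{gather*}
Set $\lambda=\Lambda/h$, multiply the last equation by $h$ and let $h\to0$. The nonzero roots then solve
\begin{equation}\label{cubic}
(1+\kappa_0)\Lambda^3+2i\Omega\Lambda+2k\cos\gamma=0 .
\end{equation}
For $k>0$ there is no imaginary root. A double root would satisfy $2i\Omega\Lambda+3k\cos\gamma=0$ and be imaginary, so all roots are simple. By continuity from $\Omega=0$, exactly two roots $\Lambda_1,\Lambda_2$ have a positive real part.

Similarly, $\lambda=\Lambda/h^{3/2}$ leads to $\kappa_0\Lambda^2+i\omega_0(1+\kappa_0)=0$, which has a simple root $\Lambda_3$ with positive real part. The three roots extend smoothly in $(k,\Omega,h^{1/2})$. The corresponding values of $B_\lambda$ are $B_1,B_2=-i+O(h)$ and $B_3=i/\kappa_0+O(h^{1/2})$.

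Give these modes the amplitudes $aA\alpha_1/h$, $aA\alpha_2/h$ and $aA\alpha_3/h^{1/2}$. The boundary conditions become
\begin{gather*}
\alpha_1+\alpha_2+h^{1/2}\alpha_3=-h\cos(\theta+\gamma),\qquad
ik\Big(\frac{\alpha_1}{\Lambda_1}+\frac{\alpha_2}{\Lambda_2}+h\frac{\alpha_3}{\Lambda_3}\Big)=\sin(\theta+\gamma),\\
\sum_j\Lambda_jB_j\alpha_j=-h^2k\cot(\theta+\gamma).
\end{gather*}
At $h=0$ this system is invertible, and $\alpha_1=-\alpha_2\ne0$. Hence the $\alpha_j$ are smooth in $(k,\Omega,h^{1/2})$. Integrating in $(k,\Omega)$, the first two modes give $\cW_L$ and the third gives $\cW_S$. This proves (a).

\smallskip\noindent
$\bullet$ Since $U$ depends continuously on $h$, it is enough to prove (b) at $h=0$. If it failed, $U(0,\cdot,\cdot)$ would vanish. Differentiating at $Y=0$, we would get, for all $k$ and all polynomials $Q$,
\[
\int A\,\alpha_1\,\big(Q(\Lambda_1)-Q(\Lambda_2)\big)\,d\Omega=0 .
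\]
For fixed $k$, a root of \eqref{cubic} determines $\Omega$. So $\Lambda_1$ and $\Lambda_2$ describe two disjoint simple arcs as $\Omega$ runs over a compact interval. By Lavrentiev's theorem, polynomials are dense in the continuous functions on the union of these arcs. Thus $A=0$, a contradiction.

\smallskip\noindent
$\bullet$ On the exponential in \eqref{inc}, $x\p_x+y\p_y$ acts as $k\p_k$. So $Z^\alpha\cW_I$ has the form \eqref{inc} with another $A$. The $\Omega$-derivative of the phase is
\[
-h\Big(t+\frac{ky}{\sin^2(\theta+\gamma)\cos\theta}\Big).
\]
Integrating by parts in $\Omega$, we find that for $t\ge0$ the Fourier transform in $x$ of $\nabla^jZ^\alpha\cW_I$ is $O(a\jb{h(t+y)}^{-n})$. This gives (c).
\end{proof}

\section{The linearized system below the threshold}\label{sLin}

Consider, for $V=(v,b)$ with $\dv v=0$ and the boundary conditions of \eqref{B},
\begin{equation}\label{linsys}
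\p_tV+LV+\nabla p+v^0\cdot\nabla V+v\cdot\nabla\cW^0=\nu D\Delta V+\nu\dv H+F .
\end{equation}
This is understood in the weak sense. The test fields $\phi\in H^1$ have a divergence free velocity vanishing on the wall, and $\dv H$ acts by $-\int H:\nabla\phi$.

\begin{Prop}\label{key}
If $\sigma$ and $\nu$ are small enough, then for all $T\le\infty$
\begin{equation}\label{keyest}
E_T(V)\lesssim\|V(0)\|+\nu^{1/2}\|H\|_{L^2(0,T;L^2)}+\|F\|_{L^1(0,T;L^2)} .
\end{equation}
\end{Prop}

In this section we use {\bf layer units}: we set $(X,Y)=(x,y)/h$ and divide all fields by $h$. This replaces $\nu$ by $h=\eta^3$ in \eqref{linsys} and \eqref{keyest}. It replaces the amplitudes of $\cW_L,\cW_S,\cW_I$ by $s$, $sh^{1/2}$, $sh$. We assume that $s=\sigma\eta\le\eta$. The horizontal and vertical derivatives are
\[
\p_1=\cos\gamma\,\p_X-\sin\gamma\,\p_Y,\qquad \p_3=\sin\gamma\,\p_X+\cos\gamma\,\p_Y .
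\]
We write $\|f\|_*=\|\jb Y^{-2}f\|$. We freely use Hardy's inequalities: $\|f/Y\|\lesssim\|\p_Yf\|$ if $f(0)=0$, and $\|f/Y^2\|\lesssim\|\p_Y^2f\|$ if also $\p_Yf(0)=0$.

\subsection{An improved Hardy inequality}

The next definition describes what remains of \eqref{linsys} in the moving frame. Norms are taken in $L^2(dt\,dX\,dY)$. The symbol $\nabla^jH$ denotes a finite sum of space derivatives of order $j$ of possibly different functions.

\begin{Def}\label{adm}
A \emph{source of size $M$} is a distribution of the form
\[
S=\eta^3\nabla^2H+\eta^2\nabla f+\eta r,\qquad \|H\|+\|f\|+\|\jb Y^2r\|\lesssim M .
\]
A pair $(\Psi,B)$ is \emph{admissible of size $M$} if $\nabla\Psi,B\in L^2(\R;H^1(\R^2_+))$, if $\Psi=\p_Y\Psi=0$ on the wall, if $\|\nabla^2\Psi\|+\|\nabla B\|\lesssim M$, and if in $\{Y>0\}$
\[
\p_t\Delta\Psi+\p_1B=S+\p_tS',\qquad \p_tB-\p_1\Psi=g .
\]
Here $S,S'$ are sources of size $M$, and
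\[
g=\eta^3\nabla H+\eta^2f+\eta\varrho,\qquad \|H\|+\|f\|+\|\jb Y^2(\varrho,\nabla\varrho)\|\lesssim M .
\]
\end{Def}

Note that $\nabla g$ is a source. Take the Fourier transform in $(t,X)$, so that $\p_t=i\omega$ and $\nabla=(ik,\p_Y)$. Let $M(\omega,k)$ be the sum of the $L^2(dY)$ norms of all the quantities bounded by $M$ above. Then $\iint M(\omega,k)^2\,d\omega\,dk\lesssim M^2$. We fix $\mu=\frac1{10}\min(\omega_0,1-\omega_0)$.

\begin{Lem}\label{hardy}
For almost every $(\omega,k)$, the following holds after dividing by $M(\omega,k)$.
\begin{itemize}
\item[(a)] If $||\omega|-1|\ge\mu$, then $\|\p_X\Psi\|_*\lesssim\eta$. If in addition $|\omega|\le2$, each component $\Theta$ of $(\nabla\Psi,B)$ satisfies $\p_X\Theta=\p_3G+S$, where $\|G\|_*\lesssim\eta$ and $S$ is a source of size $1$.
\item[(b)] If $||\omega|-\omega_0|\ge\mu$, then $\|\Psi\|_*+\|\p_3\Psi\|_*\lesssim\eta$.
\item[(c)] If $||\omega|-1|\ge\mu$ and $||\omega|-\omega_0|\ge\mu$, then $\|\nabla\Psi\|_*+\|B\|_*\lesssim\eta$.
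\item[(d)] In all cases, $\|\p_X\Psi\|_*^2\lesssim\eta$.
\end{itemize}
\end{Lem}

\begin{proof}
We may assume that $k\ne0$ and $|\omega|\ne\omega_0$. Then $\Psi\in H_0^2(\R_+)$ and $B\in H^1(\R_+)$. The function $e=i\omega\Delta\Psi+\p_1B$ is a source of size $\jb\omega$. Set
\[
n_1=-\sin\gamma\,\p_3\Psi-i\omega\cos\gamma\,B,\qquad
n_2=\omega\cos\gamma\,\p_3\Psi+i(1-\omega^2)\sin\gamma\,B .
\]
Since $g=i\omega B-\p_1\Psi$, we have $n_1=-\p_X\Psi-g\cos\gamma$, and
\begin{gather*}
\p_X\p_3\Psi=\p_3(\p_X\Psi),\qquad \p_X\p_1\Psi=i\omega\p_XB-\p_Xg,\\
(1-\omega^2)\p_XB=-i\p_3n_2+\cos\gamma\,(e+i\omega\p_1g).
\end{gather*}
Hence (a) reduces to bounds on $\p_X\Psi$ and, for $|\omega|\le2$, on $n_2$. Part (d) follows from (a) and (b), because $\|k\Psi\|_*^2\le\|\Psi\|_*\|k^2\Psi\|$.

\step{Step 1: high frequencies.} If $|k|\ge1/\eta$, then $\|\nabla\Psi\|+\|B\|\lesssim\eta$ and there is nothing more to prove. Assume from now on that $|k|\le1/\eta$. Fix $j\in C_c^\infty(0,1)$ of integral $1$, and define the one-sided mollifier
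\[
Jf(Y)=\int j(Y')f(Y+\eta Y')\,dY' .
\]
It commutes with $\nabla$ on the half line. It satisfies $\|f-Jf\|\lesssim\eta\|\p_Yf\|$ and $\|\nabla^lJf\|\lesssim\eta^{-l}\|f\|$. In particular $\|Jg\|\lesssim\eta$.

If $|\omega|\ge2$, test the identity $-\omega^2\Delta\Psi+\p_1^2\Psi=i\omega e-\p_1g$ against $\Psi$. This gives $\|\nabla\Psi\|^2\lesssim\eta^3+\eta\|\nabla\Psi\|$, so $\|\nabla\Psi\|\lesssim\eta$. Then $i\omega JB=J\p_1\Psi+Jg$ yields $\|B\|\lesssim\eta$, and we are done.

Assume from now on that $|\omega|\le2$. Then $\|\nabla g\|\lesssim1$, and therefore $\|g\|\lesssim\eta$.

\step{Step 2: the flux along a ray.} Let $\beta$ be either square root of $1-\omega^2$, and set $q_\beta=\p_3\Psi-i\beta B$. A direct computation gives the transport equation
\begin{equation}\label{ray}
(\beta\p_1+\omega\p_3)q_\beta=-ie+(\omega\p_1-\beta\p_3)g=:S_\beta ,
\end{equation}
whose right-hand side is a source. Write
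\[
\beta\p_1+\omega\p_3=\zeta_\beta(\p_Y-\lambda_\beta),\quad \zeta_\beta=\omega\cos\gamma-\beta\sin\gamma,\quad \lambda_\beta=-ik\,\frac{\beta\cos\gamma+\omega\sin\gamma}{\zeta_\beta}.
\]
We claim that
\begin{equation}\label{flux}
\Re\lambda_\beta\ge0\quad\Longrightarrow\quad\|\zeta_\beta q_\beta\|_{L^\infty+L^2}\lesssim\eta .
\end{equation}
Indeed $JS_\beta=\eta^2\nabla\tilde f+\eta\tilde r$, where $\tilde f=Jf+\eta\nabla JH$ and
\[
\|\tilde f\|+\eta^{1/2}\|\tilde f\|_{L^\infty}+\|\tilde r\|_{L^1}\lesssim1 .
\]
Apply $J$ to \eqref{ray}, divide by $\zeta_\beta$, multiply by $\overline{Jq_\beta}$, and integrate the real part over $(Y,\infty)$. Since $\|\nabla q_\beta\|\lesssim1$, one integration by parts gives
\[
|\zeta_\beta|\,|Jq_\beta(Y)|^2\le2\Big|\int_Y^\infty\overline{Jq_\beta}\,JS_\beta\Big|\lesssim\eta^2+\eta\|Jq_\beta\|_{L^\infty}.
\]
As $|\zeta_\beta|\lesssim1$, we get $\|\zeta_\beta Jq_\beta\|_{L^\infty}\lesssim\eta$. Together with $\|q_\beta-Jq_\beta\|\lesssim\eta$, this proves \eqref{flux}.

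\step{Step 3: propagating waves, $|\omega|\le1$.} Here $\beta$ is real and \eqref{flux} applies to both roots. We have $\zeta_\beta q_\beta=n_2+\beta n_1$. So $n_2$ and $\beta n_1$ are $O(\eta)$ in $L^\infty+L^2$, which proves (a).

Next, $\zeta_\beta\zeta_{-\beta}=\omega^2-\omega_0^2$. Under the assumption of (b), it follows that $q_{\pm\beta}$, and hence $\p_3\Psi$ and $\beta B$, are $O(\eta)$ in $L^\infty+L^2$. Since $\p_3=\cos\gamma\,\p_Y+ik\sin\gamma$ and $\Psi(0)=0$,
\[
|\Psi(Y)|\lesssim\int_0^Y|\p_3\Psi|\lesssim\eta\jb Y .
\]
This proves (b). Part (c) follows from $\p_1\Psi=i\omega B-g$.

\step{Step 4: evanescent waves, $1<|\omega|\le2$.} Now $\beta$ is imaginary, $|\zeta_{\pm\beta}|\ge\cos\gamma$ and $\Re\lambda_{-\beta}=-\Re\lambda_\beta$. Choose the root with $\Re\lambda_\beta\ge0$. By \eqref{flux},
\[
\zeta_{-\beta}(\p_Y-\lambda_{-\beta})\Psi=(\omega\p_3-\beta\p_1)\Psi=\omega q_\beta+\beta g
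\]
is $O(\eta)$ in $L^\infty+L^2$. Integrating from the wall, with $\Re\lambda_{-\beta}\le0$, we get again $|\Psi(Y)|\lesssim\eta\jb Y$.

For $\phi\in H_0^1(\R_+)$, the integral $\int\p_3\phi\,\overline{\p_1\phi}$ is real, so that
\[
\|(\omega\p_3-\beta\p_1)\phi\|^2=\omega^2\|\p_3\phi\|^2+|\beta|^2\|\p_1\phi\|^2 .
\]
With $\phi=\jb Y^{-2}\Psi$, we obtain $\|\p_3\Psi\|_*+|\beta|\,\|\p_1\Psi\|_*\lesssim\eta$. Since $i\omega B=\p_1\Psi+g$, parts (a), (b) and (c) follow.
\end{proof}

\subsection{The energy production}

The following bound gains a factor $\eta^2$ over Hardy's inequality, with no exceptional frequency.

\begin{Lem}\label{bil}
Let $q(t,X,Y)$ have its time spectrum in $\{||\omega|-\omega_0|\le\mu\}$. Assume that $|\nabla^lq|+h^{-1}|\nabla^l\p_Xq|\lesssim\jb Y^{-4}$ for $l\le2$. If $(\Psi,B)$ is admissible of size $M$ and $\Theta$ is a component of $(\nabla\Psi,B)$, then
\[
\Big|\iiint q\,\Psi\,\overline{\p_X\Theta}\;dt\,dX\,dY\Big|\lesssim\eta^2M^2 .
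\]
\end{Lem}

\begin{proof}
Let $\Psi_j,\Theta_j,g_j$ be the projections on the time frequencies $I_j=[j\mu,(j+1)\mu)$. Set $M_j^2=\int_{I_j}\int M(\omega,k)^2\,dk\,d\omega$. The integral
\[
P_{jl}=\iiint q\,\Psi_j\,\overline{\p_X\Theta_l}
\]
vanishes unless $||\omega-\omega'|-\omega_0|\le\mu$ for some $\omega\in \overline{I_j}$ and $\omega'\in \overline{I_l}$. Each index thus interacts with boundedly many others, and it suffices to prove that $|P_{jl}|\lesssim\eta^2M_jM_l$.

Call an interval \emph{critical} if it is at distance less than $\mu$ from $\pm\omega_0$, and \emph{extremal} if it is at distance less than $\mu$ from $\pm1$. By the choice of $\mu$, no interval is of both types, and two interacting intervals are neither both critical nor both extremal. If one of them is critical or extremal, both lie in $[-2,2]$. The three cases below are therefore exhaustive.

\smallskip\noindent
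$\bullet$ \emph{$I_j$ is not critical, $I_l$ is not extremal, and both lie in $[-2,2]$.} By Lemma \ref{hardy}(a), $\p_X\Theta_l=\p_3G+S$. Since $q\Psi_j$ vanishes to second order on the wall, we can integrate by parts:
\[
|P_{jl}|\lesssim\eta M_l\big(\|\Psi_j\|_*+\|\p_3\Psi_j\|_*\big)+\eta^3M_l\|\nabla^2(q\Psi_j)\|+\eta^2M_l\|\nabla(q\Psi_j)\| .
\]
We conclude by Lemma \ref{hardy}(b) and Hardy's inequalities.

\smallskip\noindent
$\bullet$ \emph{$I_j$ is not extremal, and $I_l$ is neither critical nor extremal.} We write
\begin{equation}\label{Pjl}
P_{jl}=-\iiint\p_X(q\Psi_j)\,\overline{\Theta_l}.
\end{equation}
By Lemma \ref{hardy}(a), $\|\jb Y^2\p_X(q\Psi_j)\|\lesssim(\eta+h)M_j$. By Lemma \ref{hardy}(c), $\|\Theta_l\|_*\lesssim\eta M_l$.

\smallskip\noindent
$\bullet$ \emph{$I_l$ is extremal.} Then $I_j$ is not extremal, so the last bound on $\p_X(q\Psi_j)$ still holds. We have $B_l=(i\omega)^{-1}(\p_1\Psi_l+g_l)$, and the multiplier $(i\omega)^{-1}$ is bounded on $I_l$. So it is enough to bound \eqref{Pjl} with $\Theta_l$ replaced by $g_l$, or by a first derivative $\p\Psi_l$. For $g_l$, the bound follows from the form of $g$, after integrating the term $\eta^3\nabla H$ by parts. For $\p\Psi_l$, we write
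\[
-\iiint\p_X(q\Psi_j)\,\overline{\p\Psi_l}=\iiint\Big(q\,\p_X\p\Psi_j+\p q\,\p_X\Psi_j+\p(\Psi_j\p_Xq)\Big)\overline{\Psi_l}.
\]
The first term falls under the first case, with $j$ and $l$ exchanged. The second is $O(\eta^2M_jM_l)$ by Lemma \ref{hardy}(a) and (b). The third is $O(hM_jM_l)$.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

By Duhamel's formula, it is enough to treat $F=0$ on an arbitrary bounded interval $I=[t_0,T]\subset\R_+$. Let $E$ be the energy norm of $V$ on $I$, and set $M=h^{-1/2}E+\|H\|_{L^2(I;L^2)}$. We shall prove that
\begin{equation}\label{prod}
\Big|\int_I\iint(v\cdot\nabla\cW^0)\cdot V\Big|\lesssim s\eta^2M^2=\sigma hM^2 .
\end{equation}
The energy identity on the subintervals $[t_0,t]$ then gives
\[
E^2\lesssim\|V(t_0)\|^2+h^{1/2}\|H\|E+\sigma\big(E^2+h\|H\|^2\big),
\]
which proves the proposition when $\sigma$ is small.

Since $\|\nabla\cW_I\|_{L^\infty}\lesssim sh^2\jb{ht}^{-2}$ on $I$, the incident wave contributes $O(shE^2)$ to \eqref{prod}. Since $|Y\cW_S|\lesssim sh$, we have $\|v\otimes\cW_S\|\lesssim sh\|\nabla v\|$, so $\cW_S$ contributes $O(shM^2)$ after an integration by parts. Only $\cW_L$ remains.

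\step{Step 1: extension in time.} Extend $V$ to $t>T$ and to $t<t_0$ by solving
\[
\p_tV+LV+\nabla p+v^0\cdot\nabla V=\pm hD\Delta V,
\]
forward in time with the sign $+$ and backward with the sign $-$. Both problems dissipate energy, so the energy norm on $\R$ is $O(E)$. Multiply by a compactly supported time cutoff, equal to $1$ on $I$. If it varies slowly enough, the error that it creates has $L^2$ norm at most $\eta^2M$. We keep the name $V$, and set $\psi=\int_0^Yu$.

\step{Step 2: the moving frame.} Define
\[
d=s\,\Re\Big[\frac i{\omega_0}e^{-i\omega_0t}U(ht,hX,Y)\Big],\qquad \Phi(t,X,Y)=(t,X+d,Y).
\]
Since $\p_Xd=O(sh)$, $\Phi$ is a diffeomorphism. Its velocity $\tilde u=(\p_td)\circ\Phi^{-1}$ satisfies $v_L-(\tilde u,0)=O(sh)$. We claim that
\begin{equation}\label{Dt}
(\p_t+\tilde u\p_X)V+LV+\nabla p=\eta^3\nabla H'+\eta^2f+\eta\varrho,
\end{equation}
where $H',f,\varrho$ obey the bounds required of $g$ in Definition \ref{adm}. The terms are sorted as follows.
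\begin{itemize}
\item $\eta^3\nabla H'$ contains the viscous terms, $h\mathbf 1_I\dv H$, $\mathbf 1_I\dv(v\otimes\cW_S)$ and
\[
v_S\cdot\nabla V=\p_Y(\psi_S\p_XV)-\p_X(\psi_S\p_YV),\qquad \psi_S=-\int_Y^\infty u_S=O(sh).
\]
\item $\eta^2f$ contains the cutoff error and $(v_I+v_L-(\tilde u,0))\cdot\nabla V$, whose norm is $O(shM)$. It also contains $\mathbf 1_Iv\cdot\nabla\cW_I$, whose norm is $O(sh^{3/2}E)$.
\item $\eta\varrho=-\mathbf 1_Iv\cdot\nabla\cW_L$. Here we use Hardy's inequality and $s\le\eta$.
\end{itemize}

Set $\Psi=\psi\circ\Phi$ and $B=b\circ\Phi$. Take the curl of the first two components of \eqref{Dt}, keep the third one, and compose with $\Phi$. The operator $\p_t+\tilde u\p_X$ becomes $\p_t$. Each space derivative $\p$ becomes $\p+c\,\p_X$, where $c$ denotes a coefficient which is $O(s\jb Y^{-n})$ for all $n$, together with its derivatives.

The form of the right-hand sides is preserved. On the left-hand sides, the new terms are
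\[
c\nabla^2\Psi+c\nabla\Psi+c\nabla B+\p_t(c\nabla^2\Psi+c\nabla\Psi)
\]
in the vorticity equation, and $c\,\p_X\Psi$ in the buoyancy equation. By Hardy's inequality, they have the form $\eta r+\p_t(\eta r')$ and $\eta\varrho$ respectively. Thus $(\Psi,B)$ is admissible of size $M$.

\step{Step 3: conclusion.} Let $\chi$ be the convolution of $\mathbf 1_I$ with a fixed real Schwartz function of integral $1$, whose spectrum lies in $[-\mu/2,\mu/2]$. Then $\|\chi-\mathbf 1_I\|_{L^1}\lesssim1$, uniformly in $I$. Replacing $\mathbf 1_I$ by $\chi$ in the contribution of $\cW_L$ costs $O(sE^2)=O(shM^2)$. Integrating by parts,
\begin{align*}
\iiint\chi\,(v\cdot\nabla\cW_L)\cdot V&=\iiint\chi\psi\,\big(\p_Y\cW_L\cdot\p_XV-\p_X\cW_L\cdot\p_YV\big)\\
&=\iiint\chi\psi\,\big(\p_Yu_L\,\p_Xu+\p_Yb_L\,\p_Xb\big)+O(shM^2).
\end{align*}

We now change variables by $\Phi$. The form $\p_Xf\,dX$ is invariant. Moreover $u\circ\Phi=\p_Y\Psi+c\,\p_X\Psi$, and composing $\p_Y\cW_L$ with $\Phi$ changes it by $O(s^2h\jb Y^{-4})$. Set $(q_1,q_3)=s^{-1}\chi\,\p_Y(u_L,b_L)$. Up to $O(shM^2)$, the integral equals
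\[
s\iiint\Psi\,\big(q_1\p_X\p_Y\Psi+q_3\p_XB\big)-s\iiint c\,\p_X(q_1\Psi)\,\p_X\Psi .
\]
For small $h$, Lemma \ref{bil} applies to $q_1$ and $q_3$, so the first term is $O(s\eta^2M^2)$. By Lemma \ref{hardy}(d), the second is $O(s^2\eta M^2)$. Since $s\le\eta$, this proves \eqref{prod}. \qed

\section{The nonlinear system below the threshold}\label{sNL}

We return to the original units. Proposition \ref{key} controls nonlinear perturbations of size $O(\nu)$. The self-interaction of the layer,
\[
F^0=v^0\cdot\nabla(\cW_L+\cW_S),
\]
is too large in $L^1L^2$ to be treated as a remainder. It is not resonant, however, and we first remove it by a corrector, as in \cite{DY,BDSR}. Set $\varepsilon=\delta^2h^{1/2}=a^2\nu^{-1/2}$.

\subsection{The corrector}

\begin{Prop}\label{corr}
There is a field $\cW^1$, with divergence free velocity vanishing on the wall and with $x$-frequencies in a fixed bounded set, such that
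\[
E_\infty(\cW^1)+\|R^1\|_{L^1(\R_+;L^2)}\lesssim\varepsilon,\qquad R^1:=\p_t\cW^1+L\cW^1+\nabla p^1+F^0 .
\]
\end{Prop}

\begin{proof}
Lemma \ref{lin} gives $|u^0|+h|\p_yu^0|+|\p_yw^0|\lesssim\delta$, and therefore $|w^0|\lesssim\delta y$. Hence $F^0$ vanishes on the wall and, for all $t\in\R$,
\begin{equation}\label{F0}
|F^0|+h|\p_yF^0|\lesssim\delta^2\jb{ht}^{-n}\jb x^{-n}e^{-cy/h}.
\end{equation}
Its $x$-frequencies are bounded. Its time frequencies lie in three fixed small intervals around $0$ and $\pm2\omega_0$, which stay away from $\pm\omega_0$.

\step{Step 1: the response in the layer.} Solve
\[
\p_tu'-\omega_0b'=-F^0_1,\qquad \p_tb'+\omega_0u'=-F^0_3
\]
by a Fourier multiplier in time. On the spectrum of $F^0$, this is a convolution with a fixed Schwartz function. So $u'$ and $b'$ vanish on the wall and satisfy \eqref{F0}, as do their $(t,x)$-derivatives. Set
\[
\psi'=-\int_y^\infty u',\qquad w'=-\p_x\psi',\qquad p'=\int_y^\infty\big(F^0_2+\p_tw'-b'\cos\gamma\big).
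\]
These three functions are smaller by a factor $h$. The field $\cW'=(u',w',b')$ satisfies $E_\infty(\cW')\lesssim\varepsilon$. It leaves the remainder $(\p_xp',0,w'\cos\gamma)$, which is $O(\varepsilon)$ in $L^1L^2$. The trace $G=-\psi'|_{y=0}$ is $O(\varepsilon)$ in $L^2(dt\,dx)$.

\step{Step 2: the radiated waves.} Let $\cW''$ be the solution of the linear inviscid equations with stream function
\[
\psi''=\Re\iint\widehat G(\omega,k)\,e^{i(kx+my-\omega t)}\,d\omega\,dk,\qquad m=k\cot(\theta+\gamma),\quad\sin\theta=\omega,
\]
polarized as in \eqref{inc}. Here $\widehat G$ is normalized so that $\psi''|_{y=0}=G$. For $|\omega|\le1$ we take $\theta=\arcsin\omega$. For $|\omega|>1$ we take $\theta\in\pm\pi/2+i\R$ such that $\Im m>0$. On the spectrum of $G$, $\sin(\theta+\gamma)$ stays away from $0$, so the amplitudes of $\cW''$ and $\nabla\cW''$ are $O(|k\widehat G|)$.

For fixed $k$ and any $f(\omega)$ supported in this spectrum,
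\[
\Big\|\int f(\omega)e^{imy}d\omega\Big\|_{L^2(y>0)}\lesssim|k|^{-1/2}\|f\|_{L^2}.
\]
For $|\omega|<1$, this is Plancherel's theorem, since $|\p_\omega m|\ge|k|$. For $|\omega|>1$, it follows from $\Im m\gtrsim|k|\sqrt{\omega^2-1}$ and the boundedness of the Laplace transform on $L^2(\R_+)$. Therefore $\sup_t\|\cW''(t)\|_{H^1}\lesssim\varepsilon$.

\step{Step 3: the no-slip condition.} The slip $G_1=u''|_{y=0}$ is $O(\varepsilon)$ in $L^2(dt\,dx)$ and has a bounded spectrum. Following Kato \cite{K84}, we lift it by
\[
\cW'''=\big(-\nabla^\perp(G_1\,y\,e^{-y/\sqrt\nu}),0\big).
\]
The fields $\cW'''$, $\p_t\cW'''$ and $\sqrt\nu\,\nabla\cW'''$ are $O(\varepsilon\nu^{1/4})$ in $L^2L^2$. Hence $\cW'''$ and $\p_t\cW'''$ are $O(\varepsilon)$ in $L^1(0,2\nu^{-1/2};L^2)$.

Finally, let $\chi\in C_c^\infty(-2,2)$ equal $1$ on $[-1,1]$, and set
\[
\cW^1=\chi(\sqrt\nu\,t)\,(\cW'+\cW''+\cW''').
\]
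Then $E_\infty(\cW^1)\lesssim\varepsilon$. The derivative of the cutoff contributes $O(\varepsilon)$ to $R^1$ in $L^1L^2$. So does $(1-\chi)F^0$, by \eqref{F0}.
\end{proof}

No boundary condition on $b^1$ is needed, because its diffusion will be treated in weak form.

\subsection{The stability inequality}

We prove Theorem \ref{main}(i). The difference $V=\cW-\cW^0-\cW^1$, with velocity $v$, solves \eqref{linsys} with $V(0)=-\cW^1(0)$ and
\begin{align*}
\nu H&=\nu D\nabla\cW^1-(v+v^1)\otimes(V+\cW^1),\\
F&=\nu D\Delta\cW_I-v^0\cdot\nabla\cW_I-R^1-v^0\cdot\nabla\cW^1-v^1\cdot\nabla\cW^0 .
\end{align*}
In $L^1L^2$, the first term of $F$ is $O(a\nu^{1/2})$, and the next two are $O(\varepsilon)$. For the last two, we use $\|\p_x\cW^1\|\lesssim\|\cW^1\|$, $\|w^1/y\|\lesssim\|\p_xu^1\|$ and
\[
|u^0|+h^{-1}|w^0|+|\p_x\cW^0|+|\p_y\cW_I|+|y\p_y(\cW_L+\cW_S)|\lesssim\delta\jb{ht}^{-2}.
\]
Their norm is thus $O\big((\delta h^{-1}+\delta h^{1/2}\nu^{-1/2})\varepsilon\big)=O(s\varepsilon)$.

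Ladyzhenskaya's inequality $\|f\|_{L^4}^2\lesssim\|f\|\,\|\nabla f\|$ gives, for any two fields,
\begin{equation}\label{lady}
\nu^{-1/2}\|v\otimes V'\|_{L^2(0,T;L^2)}\lesssim\nu^{-1}E_T(V)E_T(V').
\end{equation}
Proposition \ref{key} now yields
\[
E_T(V)\lesssim\varepsilon+a\nu^{1/2}+\nu^{-1}\big(E_T(V)+\varepsilon\big)^2 .
\]
For $\sigma\le1$ we have $\varepsilon+a\nu^{1/2}\le2\nu^{19/18}=o(\nu)$. A continuity argument in $T$ proves \eqref{valid}.

Next, $V=\widetilde\cW-\cW$ solves \eqref{linsys} with $F=0$, and $\nu H$ is a sum of products of $V$ with $V$ or with $\cW-\cW^0$. By \eqref{lady},
\[
E_T(V)\lesssim\|V_0\|+\nu^{-1}\big(\nu^{19/18}+E_T(V)\big)E_T(V).
\]
The same continuity argument proves \eqref{stab}. \qed

\section{Subharmonic instability above the threshold}\label{sInst}

We prove Theorem \ref{main}(ii). We use layer units again, but keep the slow variable $x=hX$. Thus $\nabla=(\p_X,\p_Y)=(h\p_x,\p_Y)$, and $L^2$ norms are taken for $dx\,dY$. The $L^2$ norm in the original units is $h^{3/2}$ times this one.

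Fix $N$, assume that $s\le s_0\le1$ and that $\sigma$ is large, and set
\[
\ell=\log\sigma,\qquad K=\sigma^{1/4}h^{-1/3}.
\]
Then
\begin{equation}\label{param}
K\ge h^{-1/3}\ge\sigma,\qquad hK\le K^{-1}\le hK^2=s\sigma^{-1/2}.
\end{equation}
We work on $[0,T]$, where $T\asymp N\ell/s$ is defined in \eqref{T}. We write $f\la g$ for $f\le C\ell^Cg$, where $C$ may depend on $N$, on the number of derivatives and on the number of iteration steps. Finally we set
\[
\mathcal E(\cW)=\p_t\cW+L\cW+v\cdot\nabla\cW-hD\Delta\cW .
\]

\subsection{The laminar flow to high order}

For a field $m$, a source term $F$ and $t\le T$, define
\begin{align*}
[m]_j(t)&=\sum_{|\alpha|\le j}\Big(\|Z^\alpha m\|_{L^\infty(0,t;L^2)}+h^{1/2}\|\nabla Z^\alpha m\|_{L^2(0,t;L^2)}\Big),\\
|F|_j(t)&=\sum_{|\alpha|\le j}\|Z^\alpha F\|_{L^1(0,t;L^2)} .
\end{align*}
Let $\mathcal GF$ be the solution of $\p_tm+Lm+\nabla p-hD\Delta m=F$ with divergence free velocity, zero initial datum and the boundary conditions of \eqref{B}. We call such solutions \emph{mean fields}. The notation $m\cdot\nabla$ means transport by the velocity of $m$.

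\begin{Lem}\label{mean}
We have $[\mathcal GF]_j\lesssim|F|_j$. For mean fields $m$ and $m'$,
\[
|v^0\cdot\nabla m|_j+|m\cdot\nabla\cW^0|_j\la h^{1/2}[m]_{j+1},\qquad |m\cdot\nabla m'|_j\lesssim T^{1/2}[m]_{j+2}[m']_{j+2}.
\]
\end{Lem}

\begin{proof}
Translations in $x$ preserve the problem, and dilations change only its viscosity. Differentiating along the dilation group, we find that $(x\p_x+Y\p_Y)m$ solves the same problem with the source $(x\p_x+Y\p_Y)F-2hD\Delta m$. The first bound follows from the energy inequality, by induction on $j$.

The fields $Z^\alpha m$ have a divergence free velocity which vanishes on the wall, and $[x\p_x+Y\p_Y,\nabla]=-\nabla$. By Leibniz' rule, it is enough to explain the case $j=0$ of the other bounds. Write $(u,w)$ for the velocity of $m$. Lemma \ref{lin} and $\|w/Y\|\lesssim h\|\p_xu\|$ give
\[
\|v^0\cdot\nabla m\|+\|m\cdot\nabla\cW^0\|\lesssim sh\big(\|m\|+\|\p_xm\|+\|\p_Ym\|\big).
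\]
We conclude since $shT+s(hT)^{1/2}\la h^{1/2}$.

For the last bound, we use
\begin{equation}\label{agmon}
\|f\|_{L^\infty}^2\lesssim\sum_{l\le1}\|\p_x^lf\|\,\|\p_Y\p_x^lf\| .
\end{equation}
As $\p_Yw=-h\p_xu$, we get $\|w\|_{L^\infty}\lesssim h^{1/2}[m]_2$. Hence $|w\p_Ym'|_0\lesssim T^{1/2}[m]_2[m']_0$. Similarly $|uh\p_xm'|_0\lesssim(hT)^{3/4}[m]_1[m']_1$, and $hT\le1\le T$.
\end{proof}

Up to a pressure gradient, $\mathcal E(\cW^0)=v^0\cdot\nabla\cW^0-hD\Delta\cW_I$. By Lemma \ref{lin}, its norms $|\cdot|_j$ are $O(s^2hT)\la h$. We correct a remainder $R$ by adding $-\mathcal GR$, and we iterate. By Lemma \ref{mean}, each step gains a factor $\la h^{1/2}$. For any $n$, we thus obtain $\cW^{lam}=\cW^0+m^{lam}$ such that
\begin{equation}\label{lam}
[m^{lam}]_j\la h,\qquad |\mathcal E(\cW^{lam})+\nabla p|_0\la h^{3N+n/2}.
\end{equation}

On a small fixed ball around the point $(x_0,Y_0)$ of Lemma \ref{lin}(b), the fields $Z$ span all directions. So $[m]_{j+2}$ controls the $C^j$ norm of $m$ in $(x,Y)$ there. On this ball, for $t\le T$ and in every $C^j$,
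\begin{equation}\label{shear}
\cW^{lam}=(\bar u,0,\bar b)+O(\ell^Ch),\qquad \bar u+i\bar b=s\,e^{-i\omega_0t}U(0,x,Y).
\end{equation}

\subsection{The parametric resonance}

Choose a unit vector $(\xi_1,\xi_2)$ such that
\[
\xi_1\cos\gamma-\xi_2\sin\gamma=\omega_0/2 .
\]
Necessarily $\xi_1\ne0$ and $|\xi_2|<1$. Define
\[
\varphi=\xi_1\Big(X+\frac{\bar b}{\omega_0}\Big)+\xi_2Y,\qquad g=\xi_1\p_Y\bar b,\qquad \xi=\Big(\xi_1,\ \xi_2+\frac g{\omega_0}\Big).
\]
Since $\p_t\bar b=-\omega_0\bar u$, \eqref{shear} gives
\begin{equation}\label{eik}
\nabla\varphi=\xi+O(h),\qquad(\p_t+v^{lam}\cdot\nabla)\varphi=O(\ell^Ch).
\end{equation}

A \emph{wave profile} is a real pair $\mathcal A=(P,B)$ depending on $(t,x,Y,z)$, which is a trigonometric polynomial in $z$ with zero mean. We require it to be supported in the ball $\mathcal B$ of center $(x_0,Y_0)$ and radius $1/\ell$. It defines the field
\[
\cO[\mathcal A]=(\nabla^\perp\psi,B),\qquad\psi=K^{-1}|\xi|^{-2}\p_z^{-1}P,\qquad z=K\varphi .
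\]
On functions of $(t,x,Y,z)$, the derivatives act as $\nabla+K\nabla\varphi\,\p_z$ and $\p_t+K\p_t\varphi\,\p_z$. A remainder $f=(f_v,f_b)$ with zero mean in $z$ will be measured by
\[
\mathcal Rf=\big(K^{-1}\p_z^{-1}\curl f_v,\ f_b\big).
\]
The operator $\mathcal R$ loses one derivative, but no power of $K$.

Apply the linearization of $\mathcal E$ at $\cW^{lam}$ to $\cO[\mathcal A]$, and then apply $\mathcal R$. The leading terms come from
\[
\Delta\psi\simeq K\p_zP,\quad \p_1B\simeq K\Big(\frac{\omega_0}2-g\Big)\p_zB,\quad
\p_1\psi\simeq\Big(\frac{\omega_0}2-g\Big)\frac P{|\xi|^2},\quad \nabla^\perp\psi\cdot\nabla\bar b\simeq-\frac{gP}{|\xi|^2}.
\]
The result is
\begin{equation}\label{ode}
(\p_t-\mathcal M)\mathcal A+\text{error},\qquad
\mathcal M=\begin{pmatrix}0&g-\omega_0/2\\ \omega_0/(2|\xi|^2)&0\end{pmatrix}.
\end{equation}
The error is linear in $\mathcal A$, $\p_t\mathcal A$ and finitely many of their $(x,Y,z)$-derivatives and $z$-primitives. Its coefficients have three origins. Derivatives which do not fall on the phase give $K^{-1}$, the errors in \eqref{shear} and \eqref{eik} give $\ell^ChK$, and diffusion gives $hK^2$. By \eqref{param}, all these coefficients are $\la s\sigma^{-1/2}$, with their $(x,Y)$-derivatives.

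\begin{Lem}\label{floq}
If $s_0$ is small enough, then for $(x,Y)$ near $(x_0,Y_0)$ the system $\p_t\mathcal A=\mathcal M\mathcal A$ has a basis of real solutions $e^{\pm\lambda t}\mathbf p_\pm$, with
\[
\lambda=\tfrac14\,s\,|\xi_1|(1-\xi_2)\,|\p_YU(0,x,Y)|+O(s^2)\asymp s .
\]
The vectors $\mathbf p_\pm(t,x,Y)$ are periodic in $t$ and uniformly independent. All derivatives of $\mathbf p_\pm$ and of $\lambda/s$ are uniformly bounded.
\end{Lem}

\begin{proof}
After a time shift which depends smoothly on $(x,Y)$, we have $g=g_0\cos\omega_0t$, with $g_0=s|\xi_1\p_YU|$. Moreover
\[
\frac{\omega_0}{2|\xi|^2}=\frac{\omega_0}2-\xi_2g+O(g_0^2).
\]
Writing $P+iB=e^{i\omega_0t/2}\Gamma$, we obtain
\[
\p_t\Gamma=-\frac{ig}2\Big((1+\xi_2)\Gamma-(1-\xi_2)e^{-i\omega_0t}\,\overline\Gamma\Big)+O(g_0^2|\Gamma|).
\]
Let $t_*=2\pi/\omega_0$ be the period of $\mathcal M$. Integrating over one period, we find that the monodromy matrix is $-(\mathrm{Id}+g_0t_*Q(g_0))$. Here $Q$ is smooth, and $Q(0)$ is the real linear map
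\[
\Gamma\mapsto\tfrac i4(1-\xi_2)\overline\Gamma .
\]
Its eigenvalues $\pm(1-\xi_2)/4$ are simple. So the eigenvalues and eigenvectors of $Q(g_0)$ are real and smooth for small $g_0$. The monodromy has determinant $1$, since $\mathcal M$ has zero trace. Floquet's theorem concludes the proof.
\end{proof}

Let $\lambda_0=\lambda(x_0,Y_0)$, and let $C_0$ be a large constant. Define
\begin{equation}\label{T}
T=\frac{(N+1)\ell}{\lambda_0},\qquad\rho_*=C_0\,\ell\,h^{-3/2}r,\qquad\rho(t)=\rho_*e^{-\lambda_0(T-t)} .
\end{equation}
The assumption on $r$ gives
\begin{equation}\label{rho}
h^{3N}\le\rho_*\le C_0N\ell\,s/K .
\end{equation}
On $\mathcal B$ we have $|\lambda-\lambda_0|T\lesssim N$. Hence the propagator $\Pi(t,t')$ of $\mathcal M$ and its $(x,Y)$-derivatives are $\la e^{\lambda_0(t-t')}$ on $\mathcal B$, for $0\le t'\le t\le T$.

Fix a nonzero bump function $\chi$ supported in the unit ball. The leading wave profile is
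\[
\mathcal A_0=\rho_*e^{-\lambda_0T}\chi\big(\ell(x-x_0),\ell(Y-Y_0)\big)\,e^{\lambda t}\,\mathbf p_+\cos z .
\]
With constants depending on $N$ but not on $C_0$, we have
\begin{equation}\label{size}
\|\cO[\mathcal A_0](t)\|\asymp\rho(t)/\ell,\qquad\|\nabla\cO[\mathcal A_0](t)\|_{L^\infty}\lesssim K\rho(t).
\end{equation}

\subsection{Nonlinear interactions}

We look for an approximate solution
\[
\cW^{app}=\cW^{lam}+m+\cO[\mathcal A],
\]
where $m$ is a mean field. The difference $\mathcal E(\cW^{app})-\mathcal E(\cW^{lam})$, to which we add the pressure gradient of $m$, is a function of $(t,x,Y,z)$ evaluated at $z=K\varphi$. Let $R^m$ be its mean in $z$, let $f$ be the rest, and set $R^o=\mathcal Rf$.

We say that a wave profile, a mean field or a remainder has \emph{order $n$} if it satisfies the corresponding bound below, for all $j$ and all $t\le T$:
\begin{align*}
\|(\mathcal A,\p_t\mathcal A)(t)\|_{C^j}&\la\sigma^{-n/2}\rho(t),& [m]_j(t)&\la\sigma^{(1-n)/2}\rho(t)/K,\\
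\|R^o(t)\|_{C^j}&\la s\sigma^{-n/2}\rho(t),& |R^m|_j(t)&\la\sigma^{(1-n)/2}\rho(t)/K .
\end{align*}

\begin{Prop}\label{wkb}
For every $n\ge1$, there are $\mathcal A$ and $m$ such that the remainder has order $n$. Moreover $\mathcal A-\mathcal A_0$ and $m$ have order $1$ and vanish at $t=0$.
\end{Prop}

\begin{proof}
At step $0$ we take $\mathcal A=\mathcal A_0$, which has order $0$, and $m=0$. At step $n\ge1$, given a remainder of order $n$, we add
\[
\mathcal A_n(t)=-\int_0^t\Pi(t,t')R^o(t')\,dt',\qquad m_n=-\mathcal GR^m .
\]
These have order $n$, by $sT\la1$ and Lemma \ref{mean}, and they cancel the old remainder. It remains to check that the terms created at step $n\ge0$ have order $n+1$. Recall that $\rho\la s/K$.

\smallskip\noindent
$\bullet$ \emph{The error in \eqref{ode}} is $\la s\sigma^{-1/2}\sigma^{-n/2}\rho$.

\smallskip\noindent
$\bullet$ \emph{Interactions of two waves.} In $\nabla^\perp\psi\cdot\nabla$, the term of order $K$ vanishes, because $\nabla^\perp\varphi\cdot\nabla\varphi=0$. So the interaction of $\mathcal A_n$ with a wave profile of order $0$ is
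\[
\la\sigma^{-n/2}\rho^2\la s\sigma^{-n/2}\rho/K .
\]
Its oscillating part has order $n+1$, since $K\ge\sigma$. After integration in time, its mean is $\la\sigma^{-n/2}\rho/K$, which has order $n+1$ as well.

\smallskip\noindent
$\bullet$ \emph{Interactions of a mean field of order $n'$ with a wave of order $n''$}, where $n'+n''\ge n$. They have zero mean. They cost one factor $K$, so they are
\[
\la\sigma^{(1-n'-n'')/2}\rho^2\la s\sigma^{-(n+1)/2}\rho .
\]

\noindent
$\bullet$ \emph{Interactions of $m_n$ with $\cW^0$ and with mean fields.} By \eqref{lam} and \eqref{param},
\begin{equation}\label{mtot}
[m^{lam}]_j+[m]_j\la h+s/K^2\la h\sigma^{1/2}.
\end{equation}
Lemma \ref{mean} thus gives a gain $h^{1/2}+T^{1/2}h\sigma^{1/2}\la h^{1/2}\le\sigma^{-1/2}$.
\end{proof}

\subsection{Accuracy of the approximation}

Take $V_0=\cO[\mathcal A_0](0)$, so that $\widetilde\cW(0)=\cW^{app}(0)$.

\step{Step 1: the remainder in $L^2$.} Let $v=\nabla^\perp\psi\in L^2$, with $\psi=0$ on the wall. Then $\iint f_v\cdot v=-\iint\psi\curl f_v$, and
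\[
\curl f_v=K\p_zR^o_1=\frac1{\p_X\varphi}\Big(\p_X\big(R^o_1|_{z=K\varphi}\big)-h\p_xR^o_1\Big).
\]
We integrate by parts in $X$ and use $\|\psi\|_{L^2(\mathcal B)}\lesssim\|v\|$. This gives $|\iint f_v\cdot v|\lesssim\|R^o\|_{C^1}\|v\|$. By \eqref{lam}, \eqref{rho} and Proposition \ref{wkb}, it follows that $\cW^{app}$ and $\cW^{lam}$ solve the equations up to remainders which are $\la\sigma^{-n/2}\rho_*$ in $L^1(0,T;L^2)$.

\step{Step 2: the energy estimate.} We estimate $V=\widetilde\cW-\cW^{app}$. In the production term due to $\tilde m=m^{lam}+m$, we integrate by parts and absorb $\nabla V$ in the dissipation. Gronwall's lemma then involves the exponential of
\[
C\int_0^T\Big(\|\nabla\cW^0\|_{L^\infty}+\|\nabla\cO[\mathcal A]\|_{L^\infty}+h^{-1}\|\tilde m\|_{L^\infty}^2\Big)dt .
\]
By \eqref{agmon} and \eqref{mtot}, the last term contributes
\[
\la h^{-3/2}T^{1/2}h^2\sigma\la s^{1/2}h^{1/6}\le\sigma^{-1/2}.
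\]
The profile $\mathcal A-\mathcal A_0$ also contributes $\la\sigma^{-1/2}$. By \eqref{rho} and \eqref{size}, what is left is $O(sT+K\rho_*/s)=O(\ell)$.

Therefore, for $\sigma$ large depending on $n$ and $N$, the Gronwall factor is at most $\sigma^{C_N}$, where $C_N$ does not depend on $n$. The same holds for $\cW-\cW^{lam}$. We fix $n>2C_N+2$, and obtain for large $\sigma$
\[
\|(\widetilde\cW-\cW^{app})(T)\|+\|(\cW-\cW^{lam})(T)\|\le\sigma^{-1}\rho_* .
\]

\step{Step 3: conclusion.} Set $V_T=(\widetilde\cW-\cW)(T)$ and $G=\cO[\mathcal A_0](T)$. By Step 2 and Proposition \ref{wkb},
\[
\|V_T-G\|\la\sigma^{-1/2}\rho_* .
\]
So $\|V_T\|\gtrsim\rho_*/\ell$ by \eqref{size}. Moreover $\|\p_XG\|\lesssim K\|G\|$ and $\|\p_X^2G+K^2\xi_1^2G\|\la K\rho_*$. Hence
\[
K^2\|G\|^2\lesssim-\iint V_T\cdot\p_X^2G\le\|\p_XV_T\|\,\|\p_XG\|,
\]
which gives $\|\p_XV_T\|\gtrsim K\rho_*/\ell$.

We return to the original units, in which $h^{3/2}\rho_*/\ell=C_0r$ and the wavenumber is $K/h=\sigma^{1/4}\nu^{-4/9}$. Both lower bounds of Theorem \ref{main}(ii) follow if $C_0$ was chosen large enough, depending on $N$.

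Finally $\rho(0)=\sigma^{-N-1}\rho_*$, so $\|V_0\|\le\sigma^{-N}r$ for large $\sigma$. Each derivative of $V_0$ costs $O(K/h)$, and $K/h\le\nu^{-1/2}$ because $\sigma\le\nu^{-1/9}$. This completes the proof of Theorem \ref{main}. \qed

\begin{thebibliography}{99}
\bibitem{BDSR} R. Bianchini, A.-L. Dalibard, L. Saint-Raymond, Near-critical reflection of internal waves, \emph{Anal. PDE} 14 (2021); arXiv:1902.06669.
\bibitem{BFM} R. Bianchini, L. Franzoi, A. Maspero, Nonlinear instability of internal waves in the two-dimensional Boussinesq equations, arXiv:2612.05988.
\bibitem{BMP} R. Bianchini, A. Maspero, S. Pasquali, Instabilities of internal gravity waves in the two-dimensional Boussinesq system, arXiv preprint (2025).
\bibitem{BO} R. Bianchini, G. Orr\`u, Linear boundary layer analysis of the near-critical reflection of internal gravity waves with different sizes of viscosity and diffusivity, arXiv:2202.10802.
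\bibitem{BP} R. Bianchini, T. Paul, Reflection of internal gravity waves in the form of quasi-axisymmetric beams, arXiv:2205.06074.
\bibitem{Bou} B. Bourget, H. Scolan, T. Dauxois, M. Le Bars, P. Odier, S. Joubaud, Finite-size effects in parametric subharmonic instability, \emph{J. Fluid Mech.} 759 (2014).
\bibitem{CS} V. K. Chalamalla, S. Sarkar, PSI in the case of internal wave beam reflection at a uniform slope, \emph{J. Fluid Mech.} 789 (2016).
\bibitem{DJOV} T. Dauxois, S. Joubaud, P. Odier, A. Venaille, Instabilities of internal gravity wave beams, \emph{Annu. Rev. Fluid Mech.} 50 (2018).
\bibitem{DY} T. Dauxois, W. R. Young, Near-critical reflection of internal waves, \emph{J. Fluid Mech.} 390 (1999), 271--295.
\bibitem{FA} B. Fan, T. R. Akylas, Instabilities of finite-width internal wave beams: from Floquet analysis to PSI, \emph{J. Fluid Mech.} 913 (2021).
\bibitem{FV} S. Friedlander, M. M. Vishik, Instability criteria for the flow of an inviscid incompressible fluid, \emph{Phys. Rev. Lett.} 66 (1991).
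\bibitem{G} E. Grenier, On the nonlinear instability of Euler and Prandtl equations, \emph{Comm. Pure Appl. Math.} 53 (2000).
\bibitem{KA} H. H. Karimi, T. R. Akylas, Parametric subharmonic instability of internal waves: locally confined beams versus monochromatic wavetrains, \emph{J. Fluid Mech.} 757 (2014).
\bibitem{K66} T. Kato, Wave operators and similarity for some non-selfadjoint operators, \emph{Math. Ann.} 162 (1966).
\bibitem{K84} T. Kato, Remarks on zero viscosity limit for nonstationary Navier-Stokes flows with boundary, in \emph{Seminar on Nonlinear Partial Differential Equations}, Springer, 1984.
\bibitem{LH} A. Lifschitz, E. Hameiri, Local stability conditions in fluid dynamics, \emph{Phys. Fluids A} 3 (1991).
\bibitem{Ph} O. M. Phillips, \emph{The Dynamics of the Upper Ocean}, Cambridge University Press, 1966.
\end{thebibliography}

\end{document}
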